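\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{mainteo}{Theorem}
\renewcommand{\themainteo}{\Alph{mainteo}}
\newtheorem{maincoro}[mainteo]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\title[Finite index CMC hypersurfaces up to dimension eleven]{Finite index constant mean curvature hypersurfaces up to dimension eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete CMC hypersurface of finite index immersed in $\R^{n+1}$ is minimal or compact whenever $n+1\le 11$. This settles a question of do Carmo in ambient dimensions eight to eleven, where the stable Bernstein theorem is false and curvature estimates are unavailable. In the same dimensions, complete two-sided CMC hypersurfaces of finite index in a round, or nearly round, sphere are compact. We also extend Miranda's theorem on six-dimensional products to all six-manifolds with bounded geometry and non-negative sectional curvature, and we prove that its analogue in high dimensions is false: spheres of large dimension carry arbitrarily well pinched metrics that admit complete, non-compact, strongly stable immersions with non-zero constant mean curvature.
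\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hypersurfaces with constant mean curvature (CMC) are the critical points of area under a volume constraint. Let $M^n$ be such a hypersurface, immersed in a Riemannian manifold $X^{n+1}$ with unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\tr A$. Throughout the paper, $M$ is connected and has no boundary. An open set $U\subset M$ is \textit{strongly stable} if
\begin{equation}\label{stab}
\int_U \big(Ric_X(\nu)+|A|^2\big)\phi^2\le\int_U|\nabla\phi|^2
\end{equation}
for all $\phi\in C_0^\infty(U)$, and \textit{weakly stable} if this holds whenever $\int_U\phi=0$. The hypersurface has \textit{finite index} if there is a bound on the dimension of the subspaces of $C_0^\infty(M)$ all of whose non-zero elements violate \eqref{stab}. Weakly stable hypersurfaces have finite index. When $H\neq0$, the mean curvature vector makes $M$ two-sided.

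M. P. do Carmo \cite{dC} asked if a complete, non-compact, stable CMC hypersurface of $\R^{n+1}$ has to be minimal. The answer is known to be positive, even for finite index, when $n+1\le7$ (see Section \ref{related}). Our main result adds four dimensions.

\begin{mainteo}\label{A}
Let $3\le n+1\le 11$. A complete CMC hypersurface of finite index immersed in $\R^{n+1}$ is minimal or compact.
\end{mainteo}

No assumption is made on properness, topology, volume growth or the size of $A$. Theorem \ref{A} is a special case of the next statement. We say that $X$ has \textit{bounded geometry} if it is complete and has bounded sectional curvature and positive injectivity radius.

\begin{mainteo}\label{B}
There is a universal constant $\varepsilon>0$ for which the following holds. Let $X^{n+1}$ have bounded geometry, with $3\le n+1\le11$, and let $M$ be a complete two-sided CMC hypersurface of finite index immersed in $X$. Suppose that, for some constant $c\ge0$,
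\[
H^2+c>0\qquad\text{and}\qquad |sec_X-c|\le\varepsilon\,(H^2+c).
\]
Then $M$ is compact.
\end{mainteo}

\begin{maincoro}\label{C}
Let $M$ be a complete two-sided CMC hypersurface of finite index immersed in $X^{n+1}$, where $3\le n+1\le11$.
\begin{enumerate}
\item If $X$ is the round sphere, then $M$ is compact. If $M$ is also weakly stable, it is a geodesic sphere.
\item If $X=\R^{n+1}$, and $M$ is weakly stable and not minimal, then $M$ is a round sphere.
\item If $X$ has bounded geometry, $|sec_X|\le K$ and $H^2>K/\varepsilon$, then $M$ is compact.
\end{enumerate}
\end{maincoro}

I. Miranda \cite[Theorem A]{Mi} proved the alternative ``minimal or compact'' in the products $N^k\times\R^{6-k}$, where $N$ is closed and has non-negative sectional curvature. In that dimension the product structure can be dropped.

\begin{mainteo}\label{D}
Let $X^6$ have bounded geometry and non-negative sectional curvature. A complete CMC hypersurface of finite index immersed in $X$ is minimal or compact.
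\end{mainteo}

It is natural to expect Miranda's theorem to hold in every dimension. It does not, even when the Euclidean factor is trivial and $N$ is almost round.

\begin{mainteo}\label{E}
Given $\delta>0$, for all sufficiently large $n$ there are a smooth metric on $\Sph^{n+1}$ with $|sec-1|<\delta$ and a closed embedded hypersurface with non-zero constant mean curvature whose universal cover is non-compact and strongly stable.
\end{mainteo}

Thus Theorem \ref{B} also becomes false if the bound on the dimension is removed. The metrics in Theorem \ref{E} are only approximately round, and we do not decide do Carmo's question in $\R^{n+1}$ for $n+1\ge12$. Nor do we claim that eleven is the optimal dimension.

\subsection{Main ideas}

The proof of Theorem \ref{B} rests on a local inequality. If $G$ is a positive harmonic function on a strongly stable CMC hypersurface of $\R^{n+1}$, $n\le10$, then
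\begin{equation}\label{model}
\int G\,\eta^4\big(|\nabla\log G|^4+|A|^4\big)\le C\int G\,|\nabla\eta|^4
\end{equation}
for every cutoff function $\eta$. Stability and the condition $H\ne0$ provide, on each end, a bounded harmonic function that lies in $L^{1+\delta}$ for all $\delta>0$. Taking $\eta$ to be essentially a small power of $G$, we deduce that $G$ and $\nabla G$ are integrable. The flux of $G$ then vanishes, so $G$ is constant and the end has finite volume, which is impossible.

Since $\eta$ is arbitrary in \eqref{model}, we need neither a gradient estimate nor pointwise decay for $G$. Hence we need no bound on $A$. This matters from $\R^8$ on, where non-flat stable minimal hypersurfaces exist \cite{HS} and the blow-up proof of curvature bounds breaks down. To establish \eqref{model} up to $n=10$, we multiply Simons' identity by a non-constant function of $|A|/H$. The derivative of this multiplier compensates for the cubic term $H\tr A^3$.

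The hypersurface in Theorem \ref{E} is a tube around a closed locally symmetric space $\Sigma$ modelled on $O(m,m)$. This space has dimension $m^2$, while the bottom of the spectrum of its universal cover has order $m^3$. We choose $m^2\log m\ll n\ll m^3$. The first inequality lets us embed $\Sigma$ in $\Sph^{n+1}$ with bounds independent of $m$, and turn a tube of fixed radius into a CMC hypersurface by a small change of the metric. The Jacobi potential of the tube is $O(n)$, so the second inequality makes the universal cover stable.

\subsection{Related works}\label{related}

Do Carmo's question was answered in $\R^3$ by A. da Silveira \cite{Si} and by F. L\'opez and A. Ros \cite{LR}. In $\R^4$ and $\R^5$ it was answered by X. Cheng \cite{Ch} and by M. F. Elbert, B. Nelli and H. Rosenberg \cite{ENR}, and in $\R^6$ by J. Chen, H. Hong and H. Li \cite{CHL} and by I. Miranda \cite{Mi}.

The closest result to ours is due to Z. Wang \cite{Wa}, who proved Theorem \ref{A} and Corollary \ref{C}(1) for $n+1\le7$. He first bounds $A$ by means of the stable Bernstein theorem in $\R^7$ of H. Hong, H. Li and G. Wang \cite{HLW}. In hyperbolic spaces of these dimensions he obtains explicit thresholds for $H$, which we do not improve.

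In arbitrary dimension, positive answers are known under additional hypotheses. S. Ilias, B. Nelli and M. Soret \cite{INS} and B. Nelli and C. Pontuale \cite{NP} consider conditions such as subexponential volume growth. G. Niu \cite{Niu} has settled the properly embedded case.

Our method descends from the Green's function arguments of \cite{CL,CCMMR,HLW,Wa}. In particular, the idea of combining stability with the identities of Bochner and Simons and with the divergence-free tensor $A^2-\frac12|A|^2g$ is taken from \cite[Section 3]{HLW}; it was adapted to CMC hypersurfaces in \cite{Wa}. Improving integrability by means of a cutoff inequality also appears in \cite{HLW}. We add the curvature-free local form \eqref{model} and the multipliers of Lemma \ref{multipliers}.

Theorem \ref{D} combines a result of \cite{Mi} with the finiteness theory of P. Li and J. Wang \cite{LW}. The proof of Theorem \ref{E} draws on three classical ideas: non-amenable covers raise the bottom of the spectrum \cite{Br}, theta series embed arithmetic quotients, and random projections of Johnson--Lindenstrauss type nearly preserve submanifolds \cite{BW}.

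\subsection{Structure of the paper}

Section \ref{estimate} contains the integral estimate. In Section \ref{proofs} we deduce Theorems \ref{A} and \ref{B} and Corollary \ref{C}. Section \ref{six} proves Theorem \ref{D}. Section \ref{example}, which can be read independently, proves Theorem \ref{E}.

\section{An integral estimate for harmonic functions on stable CMC hypersurfaces}\label{estimate}

The purpose of this section is to prove the following version of \eqref{model}. Here and in Section \ref{proofs}, $C$ denotes a universal constant that may change from line to line.

\begin{prop}\label{local}
Let $2\le n\le10$, and suppose that $|sec_X-c|\le\Lambda$ for constants $c,\Lambda\ge0$. Let $U^n$ be a two-sided strongly stable CMC hypersurface immersed in $X^{n+1}$, not necessarily complete, and let $G$ be a positive harmonic function on $U$. Then every compactly supported Lipschitz function $\eta\ge0$ on $U$ satisfies
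\[
\int_U G\,\eta^4\big(|\nabla\log G|^4+|A|^4\big)\le C\int_U G\big(|\nabla\eta|^4+\Lambda^2\eta^4\big).
\]
\end{prop}

\subsection{Algebraic inequalities}

We orient $U$ so that $H\ge0$. To treat all dimensions at once, we add a trivial summand $\R^{10-n}$ to the tangent bundle and extend all tensors by zero. We write $I$ for the identity of the resulting bundle of rank ten, and a superscript $\circ$ for the trace-free part with respect to $I$. Set
\[
\Phi=A^\circ,\qquad t=\sqrt{\tfrac{10}{9}}\,|\Phi|,\qquad V=|A|^2=\tfrac1{10}(9t^2+H^2),
\]
\[
T=HA-A^2,\qquad E=T^\circ,\qquad N=V^2-H\tr A^3 .
\]
Note that $\tr T=H^2-V$. All decimal numbers in this section are exact.

\begin{lema}\label{algebra}
We have
\[
|E|^2\le0.576\,t^2(t+H)^2\qquad\text{and}\qquad N\le0.09\,t^2(9t-H)(t+H).
\]
\end{lema}

\begin{proof}
A trace-free symmetric $k\times k$ matrix satisfies the classical inequality $\tr\Phi^4\le\frac{k^2-3k+3}{k(k-1)}|\Phi|^4$; a proof is given in \cite[Section 3.1]{HLW}. For $k=10$ it reads $|(\Phi^2)^\circ|^2\le\frac{64}{90}|\Phi|^4$. Hence
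\[
|(\Phi^2)^\circ|\le\tfrac45t|\Phi|,\qquad |\tr\Phi^3|=|\langle(\Phi^2)^\circ,\Phi\rangle|\le\tfrac45t|\Phi|^2 .
\]
The lemma follows from the identities
\[
E=\tfrac45H\Phi-(\Phi^2)^\circ,\qquad N=|\Phi|^4-H\tr\Phi^3-\tfrac1{10}H^2|\Phi|^2 .\qedhere
\]
\end{proof}

The next lemma supplies a test function $f$ for stability and a multiplier $\psi$ for Simons' identity. Primes denote derivatives in $t$.

\begin{lema}\label{multipliers}
For $t,H\ge0$, define $f\ge0$, $D$ and $\psi$ by
\begin{gather*}
f^2=0.98t^2+0.4tH+0.6H^2,\qquad D=0.01t^2+0.6tH+0.14H^2,\\
\psi=\frac{0.822t^3+1.93t^2H+0.5tH^2+0.1H^3}{(t+H)^3},
\end{gather*}
with $\psi\equiv0.822$ if $H=0$. Then $\psi+(t+H)|\psi'|\le C$,
\begin{equation}\label{m1}
(f')^2\le t\psi'+\tfrac65\psi,
\end{equation}
and
\begin{equation}\label{m2}
\mathcal M:=f^2V-D^2-0.13824\,t^2(t+H)^2-0.1\,\psi\,t^2(9t-H)(t+H)\ \ge\ C^{-1}V^2 .
\end{equation}
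\end{lema}

\begin{proof}
The first bound follows from homogeneity. If $H=0$, then \eqref{m1} says that $0.98\le0.9864$, and $\mathcal M=0.00386\,t^4$. By homogeneity and continuity, it remains to prove \eqref{m1} and $\mathcal M>0$ when $H=1$.

In that case $(f')^2=0.98-0.548f^{-2}$ and
\[
(t+1)^4\big(t\psi'+\tfrac65\psi-0.98\big)=0.0064t^4-0.0816t^3-0.104t^2-3t-0.86 .
\]
Therefore
\begin{align*}
f^2(t+1)^4\big(t\psi'+\tfrac65\psi-(f')^2\big)
={}&t^4\,(0.006272t^2-0.077408t+0.25)\\
&+t^2\,(0.16728t^2-0.83856t+1.1828)+0.048t+0.032 .
\end{align*}
Both quadratics have negative discriminant, since
\[
0.077408^2<0.006<0.006272,\qquad 0.83856^2<0.71<4\cdot0.16728\cdot1.1828 .
\]
This proves \eqref{m1}.

The first three terms of $\mathcal M$ add up to
\[
0.74366t^4+0.07152t^3+0.13696t^2-0.128t+0.0404,
\]
and the last one is
\[
-t^2(t+1)^{-2}\,(0.7398t^4+1.6548t^3+0.257t^2+0.04t-0.01).
\]
It follows that
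\begin{align*}
50000\,(t+1)^2\mathcal M={}&t^4(193t^2-4798t+30000)+(8333t^4-3432t^2+400)\\
&+(8872t^3-2360t+1620).
\end{align*}
The first bracket is positive because $4798^2=23020804<4\cdot193\cdot30000$. The second is positive because $3432^2=11778624<4\cdot8333\cdot400$. For the third, $2360t<1620$ if $t\le0.6$, and $2360t<8872t^3$ if $t\ge0.6$.
\end{proof}

\subsection{Weighted inequalities}

In the setting of Proposition \ref{local}, let
\[
u=-\log G,\qquad p=\nabla u,\qquad z=|p|^2,\qquad S=\nabla^2u .
\]
Since $G$ is harmonic, $\tr S=z$. The tensors
\[
P=p\otimes p-\tfrac{z}{10}I,\qquad Z=S-\tfrac19(zI-p\otimes p)
\]
are trace-free and satisfy
\begin{equation}\label{PZ}
\begin{gathered}
|P|^2=\tfrac9{10}z^2,\qquad Zp=Sp,\qquad\langle Z,P\rangle=S(p,p),\\
S-p\otimes p=Z-\tfrac{10}9P,\qquad |S|^2=|Z|^2+\tfrac19z^2-\tfrac29S(p,p).
\end{gathered}
\end{equation}

To keep track of error terms, put $\Q=z^2+|S|^2+V^2+|\nabla A|^2$ and
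\[
\mathcal R=\int_UG\Big(\eta^3|\nabla\eta|\,\Q^{3/4}+\eta^2|\nabla\eta|^2\Q^{1/2}+\eta^4\Lambda\,\Q^{1/2}+\eta^4\Lambda^2\Big).
\]
For functions $a,b$ on $U$, we write $a\preceq b$ if $\int_UG\eta^4(a-b)\le C\mathcal R$. We write $a\approx b$ if both $a\preceq b$ and $b\preceq a$. In particular, any term of size $O(\Lambda\Q^{1/2}+\Lambda^2)$ is $\approx0$.

If $Y$ is a locally Lipschitz vector field with $|Y|\le C\Q^{3/4}$, the divergence theorem applied to $G\eta^4Y$ gives
\begin{equation}\label{div}
\dv Y\approx\langle Y,p\rangle .
\end{equation}
Taking $Y=hp$ and using $\dv p=|p|^2$, we get
\begin{equation}\label{transport}
\langle\nabla h,p\rangle\approx0\quad\text{for every locally Lipschitz $h$ with }|h|\le C\Q^{1/2}.
\end{equation}

The curvature tensor of $X$ differs by $O(\Lambda)$ from that of constant curvature $c$. Since $H$ is constant, the Codazzi equation shows that
\begin{equation}\label{codazzi}
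\nabla A=\Xi+O(\Lambda),\quad\text{with $\Xi$ totally symmetric and trace-free.}
\end{equation}

\begin{lema}[\textit{cf.} \cite{HLW,Wa}]\label{identities}
The following relations hold:
\begin{gather}
\langle Z,P\rangle\approx0,\qquad \langle E,Z\rangle\approx\tfrac{10}9\langle E,P\rangle,\label{orth}\\
|Z|^2+\tfrac19z^2+\langle E,P\rangle+\tfrac1{10}(H^2-V)z\preceq0 .\label{bochner}
\end{gather}
Moreover, if $h$ is locally Lipschitz, with $|h|\le C\Q^{1/4}$ and $|\nabla h|\le C\Q^{1/2}$, then
\begin{equation}\label{wstab}
\big(V-\tfrac14z\big)h^2\preceq|\nabla h|^2 .
\end{equation}
\end{lema}

\begin{proof}
The first relation in \eqref{orth} is \eqref{transport} with $h=z$. By \eqref{codazzi}, the tensor $T-\frac12(\tr T)I$ has divergence $O(\Lambda|A|)$. Hence \eqref{div}, with $Y=Tp-\frac12(\tr T)p$, gives $\langle T,S-p\otimes p\rangle\approx0$. By \eqref{PZ}, this is the second relation.

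Bochner's formula reads
\[
\dv(Sp)=|S|^2+2S(p,p)+Ric_U(p,p).
\]
As $c\ge0$, the Gauss equation gives $Ric_U(p,p)\ge T(p,p)-C\Lambda z$. So \eqref{div} and $S(p,p)\approx0$ imply $|S|^2+T(p,p)\preceq0$. In view of \eqref{PZ}, this is \eqref{bochner}.

Finally, we insert $\phi=hG^{1/2}\eta^2$ in \eqref{stab} and use $Ric_X(\nu)\ge-n\Lambda$. We obtain
\[
Vh^2\preceq\big|\nabla h-\tfrac12hp\big|^2=|\nabla h|^2+\tfrac14zh^2-\tfrac12\langle\nabla h^2,p\rangle .
\]
The last term is $\approx0$ by \eqref{transport}.
\end{proof}

\begin{lema}\label{simons}
With $\psi=\psi(t)$ as in Lemma \ref{multipliers}, we have
\begin{equation}\label{wsimons}
\big(t\psi'+\tfrac65\psi\big)|\nabla t|^2\preceq0.1\,\psi\,t^2(9t-H)(t+H).
\end{equation}
In addition, $|\nabla A|^2\preceq CV^2$.
\end{lema}

\begin{proof}
We use Simons' identity in divergence form, which avoids derivatives of the ambient curvature. With summation over repeated indices, let
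\[
Y_i=A_{jk}\nabla_jA_{ik}-A_{ik}\nabla_jA_{jk}.
\]
Let $\kappa_i$ be the principal curvatures, and $K_{ij}$ the sectional curvatures of $U$ in the principal planes. Commuting derivatives gives
\[
\dv Y=\nabla_iA_{jk}\nabla_jA_{ik}-|\dv A|^2+\sum_{i<j}K_{ij}(\kappa_i-\kappa_j)^2 .
\]
Here $K_{ij}\ge\kappa_i\kappa_j-\Lambda$ and $\sum_{i<j}\kappa_i\kappa_j(\kappa_i-\kappa_j)^2=-N$. Together with \eqref{codazzi}, this yields
\begin{equation}\label{Y}
Y=\tfrac9{10}t\nabla t+O(\Lambda|A|),\qquad \dv Y\ge|\nabla A|^2-N-C\Lambda(\Q^{1/2}+\Lambda).
\end{equation}
Now \eqref{div} and \eqref{transport}, with $h=t^2$, give $|\nabla A|^2\preceq N\le CV^2$.

Next we recall the refined Kato inequality of \cite{SSY}. In a frame that diagonalizes $\Phi$, the bound $\Xi_{kkk}^2\le9\sum_{i\ne k}\Xi_{iik}^2$ for each $k$ implies
\[
\sum_k\Big(\sum_i\Phi_{ii}\Xi_{iik}\Big)^2\le|\Phi|^2\sum_{i,k}\Xi_{iik}^2
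\le\tfrac56|\Phi|^2\sum_k\Big(\Xi_{kkk}^2+3\sum_{i\ne k}\Xi_{iik}^2\Big)\le\tfrac56|\Phi|^2|\Xi|^2 .
\]
The function $t$ is locally Lipschitz, and $\nabla t=0$ almost everywhere on $\{t=0\}$. Hence, almost everywhere,
\[
\tfrac{10}9|\nabla A|^2\ge\tfrac65|\nabla t|^2-C\Lambda(\Q^{1/2}+\Lambda).
\]

We apply \eqref{div} to $\frac{10}9\psi(t)Y$. Using \eqref{Y}, $\psi>0$ and $|A||\psi'|\le C$, we find
\[
\big(t\psi'+\tfrac65\psi\big)|\nabla t|^2-\tfrac{10}9\psi N\preceq t\psi\,\langle\nabla t,p\rangle .
\]
The right-hand side is $\approx0$, by \eqref{transport} with $h=\int_0^t\tau\psi(\tau)\,d\tau$. Lemma \ref{algebra} now gives \eqref{wsimons}.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

Since $Z$ is trace-free and $Zp=Sp$, we have $|\nabla\sqrt z|^2\le\frac9{10}|Z|^2$ almost everywhere. Thus \eqref{wstab}, with $h=\sqrt z$, gives $Vz-\frac14z^2\preceq\frac9{10}|Z|^2$. Adding $\frac{10}{27}$ times this relation to \eqref{bochner}, we obtain
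\begin{equation}\label{step1}
\tfrac23|Z|^2+\langle E,P\rangle+\tfrac1{54}z^2+bz\preceq0,
\end{equation}
where
\[
b=\tfrac1{10}H^2+\tfrac{73}{270}V=\tfrac{73}{300}t^2+\tfrac{343}{2700}H^2 .
\]
By \eqref{orth}, and because $\frac45\big(\frac{10}9+\frac5{36}\big)=1$,
\[
0\le\tfrac23\big|Z+\tfrac35E+\tfrac5{36}P\big|^2\approx\tfrac23|Z|^2+\langle E,P\rangle+\tfrac6{25}|E|^2+\tfrac5{432}z^2 .
\]
Combining this with \eqref{step1} and Lemma \ref{algebra} gives
\begin{equation}\label{step2}
\tfrac1{144}z^2+bz\preceq\tfrac6{25}|E|^2\le0.13824\,t^2(t+H)^2 .
\end{equation}

On the other hand, \eqref{wstab} with $h=f(t)$, followed by \eqref{m1} and \eqref{wsimons}, gives
\begin{equation}\label{step3}
f^2V-\tfrac14f^2z\preceq0.1\,\psi\,t^2(9t-H)(t+H).
\end{equation}
Observe that
\[
6\big(\tfrac14f^2-b\big)=0.01t^2+0.6tH+\tfrac{31}{225}H^2\le D .
\]
The sum of \eqref{step2} and \eqref{step3} therefore implies
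\[
\big(\tfrac1{12}z-D\big)^2+\mathcal M\preceq0 .
\]

By \eqref{m2} and $D\le CV$, we conclude that $z^2+V^2\preceq0$. Then \eqref{bochner} gives $|Z|^2\preceq0$, and Lemma \ref{simons} gives $|\nabla A|^2\preceq0$. Hence $\Q\preceq0$. By Young's inequality,
\[
\int_UG\eta^4\Q\le C\mathcal R\le\frac12\int_UG\eta^4\Q+C\int_UG\big(|\nabla\eta|^4+\Lambda^2\eta^4\big),
\]
and the proposition follows. \qed

\section{Proof of Theorems \ref{A} and \ref{B}}\label{proofs}

We will use two standard facts about a complete two-sided CMC hypersurface $M$. If $M$ has finite index, it is strongly stable outside a compact set \cite[Proposition 1]{FC}. If the ambient space has bounded geometry, every unbounded component of the complement of a compact subset of $M$ has infinite volume (\cite{Fr}; see also \cite[Section 2]{CCZ}).

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $M$ is not compact. Choose a non-empty smooth compact domain whose complement is strongly stable, and let $U$ be an unbounded component of this complement. Put
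\[
\Lambda=\varepsilon(H^2+c),\qquad\lambda=\tfrac1{20}(H^2+c)>0 .
\]
If $\varepsilon\le\frac1{200}$, then $Ric_X(\nu)+|A|^2\ge nc-n\Lambda+H^2/n\ge\lambda$. Hence
\begin{equation}\label{poincare}
\lambda\int_U\phi^2\le\int_U|\nabla\phi|^2
\end{equation}
for all compactly supported $\phi\in W^{1,2}(U)$. We fix a smooth function $0\le\zeta\le1$ on $\overline U$ that vanishes near $\partial U$ and equals $1$ outside a compact set.

\smallskip
\noindent\textit{Step 1: a harmonic function in $L^{1+\delta}$.}
Exhaust $M$ by large smooth precompact domains $\Omega_j$. Let $G_j$ be harmonic on $U\cap\Omega_j$, equal to $1$ on $\partial U$ and to $0$ on $U\setminus\Omega_j$. The functions $G_j$ increase to a harmonic function $0<G\le1$, which is smooth up to $\partial U$ and equals $1$ there. The fluxes $\int_{\partial U}|\nabla G_j|$ do not increase with $j$. For $\delta>0$, conservation of flux and the coarea formula give
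\[
\delta\int_{\{G_j>0\}}G_j^{\delta-1}|\nabla G_j|^2=\int_{\partial U}|\nabla G_j| .
\]
So the functions $\zeta G_j^{(1+\delta)/2}$ have Dirichlet energy bounded independently of $j$. By \eqref{poincare} and monotone convergence,
\begin{equation}\label{Lp}
G\in L^{1+\delta}(U)\quad\text{for every }\delta>0 .
\end{equation}

\smallskip
\noindent\textit{Step 2: absorbing the ambient curvature.}
Let $z=|\nabla\log G|^2$. Applying \eqref{poincare} to $G^{1/2}\eta^2$, we get
\[
\lambda\int_UG\eta^4\le\int_UG\big(\tfrac12z\eta^4+8\eta^2|\nabla\eta|^2\big).
\]
By the Cauchy--Schwarz inequality, $\lambda^2\int_UG\eta^4\le C\int_UG(z^2\eta^4+|\nabla\eta|^4)$. We combine this with Proposition \ref{local}. Since $\Lambda=20\varepsilon\lambda$, the term containing $\Lambda$ is absorbed when $\varepsilon$ is a small enough universal constant. We are left with
\begin{equation}\label{clean}
\int_UG\eta^4(z^2+\lambda^2)\le C\int_UG|\nabla\eta|^4 .
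\end{equation}

\smallskip
\noindent\textit{Step 3: passing to the exponent one.}
Let $0\le\chi_R\le1$ be a compactly supported Lipschitz function on $M$ that equals $1$ on the intrinsic ball of radius $R$ about a fixed point and satisfies $|\nabla\chi_R|\le1/R$. For $\eta=\zeta\chi_RG^\delta$ we have
\[
|\nabla\eta|^4\le27\big(|\nabla\zeta|^4+R^{-4}G^{4\delta}+\delta^4z^2\eta^4\big).
\]
For all small $\delta$, the last term is absorbed by the left-hand side of \eqref{clean}. By \eqref{Lp}, the contribution of the middle term tends to zero as $R\to\infty$. Therefore
\[
\int_U\zeta^4G^{1+4\delta}(z^2+\lambda^2)\le C\int_U|\nabla\zeta|^4 ,
\]
with $C$ independent of $\delta$. Letting $\delta\to0$, we find $\int_UG(1+z^2)<\infty$.

Since $U$ has infinite volume, $G$ is not constant. By the Hopf lemma, $\int_{\partial U}|\nabla G|>0$. On the other hand, $|\nabla G|=G\sqrt z$ is integrable, so for large $R$
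\[
\int_{\partial U}|\nabla G|=\int_U\langle\nabla G,\nabla\chi_R\rangle\le\frac1R\int_U|\nabla G|\longrightarrow0 .
\]
This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{C}]
Theorem \ref{A} and item (3) follow from Theorem \ref{B} with $c=0$. Compactness in the unit sphere is the case $c=1$. Compact weakly stable CMC hypersurfaces of $\R^{n+1}$ and $\Sph^{n+1}$ are geodesic spheres \cite{BdC,BdCE}, which gives the remaining assertions.
\end{proof}

\section{Six-dimensional manifolds with non-negative sectional curvature}\label{six}

We prove Theorem \ref{D} by showing that the topological hypotheses of the following result are automatic.

\begin{teo}[{\cite[Theorem 6.3(2)]{Mi}}]\label{miranda}
Let $X^6$ be orientable, with bounded geometry and $sec_X\ge0$. A complete non-minimal CMC hypersurface $M$ of finite index immersed in $X$ is compact, provided that it has finitely many ends and $\dim H^1_c(M;\R)<\infty$.
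\end{teo}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $M$ is neither minimal nor compact. Finite index is equivalent to the existence of a positive Jacobi function outside a compact set \cite{De}, so it passes to finite covers. We may thus assume that $X$ is orientable.

Each principal curvature satisfies
\[
\kappa_i(H-\kappa_i)\ge-2|\kappa_i|\Big(\sum_{j\ne i}\kappa_j^2\Big)^{1/2}\ge-|A|^2 .
\]
The Gauss equation then gives $Ric_M\ge-|A|^2$. Also, $-\Delta-|A|^2$ is non-negative outside a compact set. On a complete manifold, these two properties imply that the space $\mathcal H^1$ of $L^2$ harmonic $1$-forms is finite dimensional (\cite[Theorem 1.1]{PRS}, which extends \cite{LW}).

By \cite[Theorem 3.8]{Mi}, the bottom of the spectrum of $M$ is positive. Let $\alpha$ be a closed, compactly supported $1$-form whose orthogonal projection to $\mathcal H^1$ vanishes. Then $\alpha$ is an $L^2$ limit of forms $dh_j$ with $h_j\in C_0^\infty(M)$. By the positivity of the spectrum, $h_j$ converges in $L^2$ to a function $h$ with $dh=\alpha$. Outside a smooth compact domain, $h$ is locally constant. Every end has infinite volume, so $h$ has compact support.

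Thus $H^1_c(M;\R)$ injects into $\mathcal H^1$. The number of ends of $M$ is at most $1+\dim H^1_c(M;\R)$, so it is finite as well. This contradicts Theorem \ref{miranda}.
\end{proof}

\section{Stable CMC hypersurfaces in almost round spheres of high dimension}\label{example}

This section contains the proof of Theorem \ref{E}, and its notation is independent of the previous ones. We take $n$ large and set
\[
m=\lfloor n^{2/5}\rfloor,\qquad q=m^2,\qquad s=m^6,\qquad\ell=m^{12}.
\]
The positive constants $C$, $c$, $C_j$ are \textit{independent of $m$ and $n$}, and $o(1)$ refers to $n\to\infty$. Except in the expression $|A|^2$, the norm of a tensor is its operator norm, that is, its supremum on unit vectors. In this norm, the product and chain rules give estimates that do not depend on the dimension.

\subsection{An arithmetic locally symmetric space}

Let $\sigma$ be the Galois conjugation of $\mathcal O=\Z[\sqrt2]$. On $L=\mathcal O^{2m}$ consider the form
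\[
B(v,w)=\sum_{i\le m}v_iw_i-(\sqrt2-1)\sum_{i>m}v_iw_i .
\]
It has signature $(m,m)$, and its conjugate $B^\sigma$ is positive definite. The map $v\mapsto(v,v^\sigma)$ realizes $L$ as a lattice in $W=\R^{2m}\oplus\R^{2m}$.

Let $\Y=O(m,m)/(O(m)\times O(m))$. A point $y\in\Y$ is an inner product $B_y$ on $\R^{2m}$ with an orthonormal basis in which $B$ is diagonal with entries $\pm1$. The eigenvalues of $B_{y'}$ relative to $B_y$ have the form $e^{\pm2t_1},\dots,e^{\pm2t_m}$, and we normalize the symmetric metric by
\[
\dist(y,y')^2=\sum t_i^2 .
\]
Then $\Y$ is a Hadamard manifold of dimension $q$, whose restricted roots $\pm t_i\pm t_j$ have multiplicity one (see \cite{He}). Consequently $-2\le sec_{\Y}\le0$. The half-sum of the positive roots is $\rho=(m-1,\dots,1,0)$, and a Busemann function $h$ in the direction of $\rho$ satisfies
\begin{equation}\label{busemann}
|\nabla h|=1,\qquad\Delta h=2|\rho|\ge m^{3/2}.
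\end{equation}

Each $y\in\Y$ defines a Euclidean norm $|\cdot|_y$ on $W$, given by $B_y\oplus B^\sigma$. For $v,w\in L$,
\begin{equation}\label{CS}
|B(v,w)|+|B(v,w)^\sigma|\le|v|_y|w|_y .
\end{equation}
A non-zero $a\in\mathcal O$ has $|aa^\sigma|\ge1$, hence $|a|+|a^\sigma|\ge2$. As $B^\sigma$ is definite, it follows that $|v|_y\ge\sqrt2$ for all $v\in L\setminus\{0\}$.

The form $\beta=\frac1{2\sqrt2}\big(B\oplus(-B^\sigma)\big)$ is integral and unimodular on $L$, because $\sqrt2-1$ is a unit. The functional $\beta(v,\cdot)$ has norm $|v|_y/(2\sqrt2)$. Hence $L$ has covolume $8^m$, and non-zero vectors of the dual lattice have norm at least $\frac12$.

By the transference theorem \cite{Ba}, the last successive minimum of a lattice times the first minimum of its dual is at most the rank. So $L$ contains $4m$ independent vectors of norm at most $8m$. Passing from these vectors to a basis costs at most a factor $2m$ \cite[Chapter V]{Ca}. Thus
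\begin{equation}\label{basis}
\text{for each $y\in\Y$, the lattice $L$ has a $\Z$-basis $b_1,\dots,b_{4m}$ with $|b_i|_y\le m^3$.}
\end{equation}

A $\Z$-linear map $\gamma:L\to L$ that preserves $B$ is bijective, since it preserves $\beta$. It is then $\mathcal O$-linear, since $B$ is non-degenerate. It acts isometrically on $\Y$, with $|\gamma v|_{\gamma y}=|v|_y$. Let $\Gamma$ be the group of such maps that induce the identity on $L/\ell L$, and let $\Sigma=\Gamma\backslash\Y$.

\begin{lema}\label{cover}
The quotient $\Sigma$ is a closed manifold with injectivity radius at least $1$. For $0<\epsilon\le1$, it is covered by at most $(m/\epsilon)^{Cm^2}$ balls of radius $\epsilon$.
\end{lema}

\begin{proof}
Let $\gamma\in\Gamma$ satisfy $\dist(y,\gamma y)\le2$, and take $b_i$ as in \eqref{basis}. The vectors $\gamma b_i-b_i\in\ell L$ have norm at most $(e^2+1)m^3<\ell$, so they vanish and $\gamma=1$. This gives the bound on the injectivity radius.

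Consider an $\epsilon$-separated subset of $\Sigma$. For each of its points, choose a lift $y$ and a basis as in \eqref{basis}, and record the numbers $B(b_i,b_j)$ and the classes of the $b_i$ modulo $\ell L$. By \eqref{CS}, there are at most $m^{Cm^2}$ possible records. Points with the same record can be moved by elements of $\Gamma$ so that their bases coincide.

For each point $y$ of such a family, let $g_y$ be the matrix of the common basis in a $|\cdot|_y$-orthonormal frame. Its entries are at most $m^3$ in absolute value, and $|\det g_y|\ge1$. Let $\mathcal U$ be the set of $4m\times4m$ matrices with entries at most $\epsilon/m^2$ in absolute value.

If $(I+\mathcal U)g_y$ meets $(I+\mathcal U)g_{y'}$, then the norms $|\cdot|_y$ and $|\cdot|_{y'}$ agree up to a factor $e^{9\epsilon/m}$, so $\dist(y,y')\le9\epsilon/\sqrt m<\epsilon$. These sets are therefore disjoint. Each has Lebesgue measure at least $(2\epsilon/m^2)^{16m^2}$, and all lie in a cube of side $4m^3$. So the family has at most $(2m^5/\epsilon)^{16m^2}$ points. The covering bound follows. Being complete and totally bounded, $\Sigma$ is compact.
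\end{proof}

\subsection{Embeddings with bounds independent of the dimension}

Define a map $\Theta$ from $\Y$ to the Euclidean space $\R^{L/\ell L}$ by
\[
\Theta(y)(a+\ell L)=c_m\sum_{v\in a+\ell L}e^{-\pi|v|_y^2/s^2},\qquad c_m^2=32^ms^{-4m}.
\]
It is $\Gamma$-invariant, so it descends to $\Sigma$.

\begin{lema}\label{theta}
Uniformly on $\Sigma$ and for unit tangent vectors $e$,
\[
|\Theta|=1+o(1),\quad|d\Theta(e)|=1+o(1),\quad\langle\Theta,d\Theta(e)\rangle=o(1),\quad|\nabla^j\Theta|\le C_j .
\]
Moreover, $|\Theta(y)-\Theta(y')|\ge c\min\{1,\dist_\Sigma(y,y')\}$.
\end{lema}

\begin{proof}
\textit{Step 1: inner products.}
Call $y,y'\in\Y$ \textit{compatible} if $L$ has a basis with $|b_i|_y,|b_i|_{y'}\le m^4$. Suppose that this is the case. For $a\in L$, let $\tau_a$ be the isometry of $\R^{L/\ell L}$ given by translation by $a$. Then
\[
\langle\tau_a\Theta(y),\Theta(y')\rangle=c_m^2\sum_{w\in a+\ell L}\ \sum_{v\in L}e^{-\pi(|v+w|_y^2+|v|_{y'}^2)/s^2}.
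\]
Let $Q(v)=|v|_y^2+|v|_{y'}^2$, let $Q^*$ be the dual form, and let
\[
Q^\flat(w)=\min_{v\in W}\big(|v+w|_y^2+|v|_{y'}^2\big).
\]
The covolume of $L$ with respect to $Q$ is $32^m\prod\cosh t_i$. Completing the square in $v$ and applying Poisson summation, we obtain
\[
\langle\tau_a\Theta(y),\Theta(y')\rangle=\Big(\prod_i\sech t_i\Big)\sum_{w\in a+\ell L}e^{-\pi Q^\flat(w)/s^2}\,(1+\theta_w),
\qquad|\theta_w|\le\sum_{\xi\in L^*\setminus\{0\}}e^{-\pi s^2Q^*(\xi)} .
\]

For $\xi\in L^*$, the integers $k_i=\xi(b_i)$ satisfy $k_i^2\le2m^8Q^*(\xi)$. For $w\in\ell L$, the integers $k_i=\beta(w,b_i)/\ell$ satisfy $\ell^2k_i^2\le2m^8Q^\flat(w)$, as one sees by writing $w=(v+w)-v$. In the two cases, the vector $k\in\Z^{4m}$ determines $\xi$ or $w$, and we get respectively
\[
s^2Q^*(\xi)\ge\tfrac18m^3|k|^2,\qquad Q^\flat(w)/s^2\ge\tfrac18m^3|k|^2 .
\]
For any fixed $c>0$ we have $\sum_{k\ne0}e^{-cm^3|k|^2}=O(e^{-m})$. Taking $a=0$, we conclude that compatible points satisfy
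\begin{equation}\label{kernel}
\langle\Theta(y),\Theta(y')\rangle=\prod_i\sech t_i+O(e^{-m}).
\end{equation}

Now take $y'=y$, so that $Q^\flat(w)=\frac12|w|_y^2$. Let $w_0$ be a shortest vector of $a+\ell L$, and write $\|a\|_y=|w_0|_y$. Any other vector $w$ of this class has $|w|_y\ge\frac12|w-w_0|_y$. The same estimate therefore gives
\begin{equation}\label{auto}
\langle\tau_a\Theta(y),\Theta(y)\rangle=e^{-\pi\|a\|_y^2/(2s^2)}+O(e^{-m}).
\end{equation}

\smallskip
\noindent\textit{Step 2: derivatives.}
Let $y(t)$ be a unit speed geodesic. The function $x(t)=\pi|v|_{y(t)}^2/s^2$ satisfies $|x^{(j)}|\le2^jx$. Hence
\[
|\partial_t^je^{-x}|\le C_j(1+x)^je^{-x}\le C_jm^je^{-(1-1/m)x}.
\]
Replacing $s^2$ by $s^2/(1-1/m)$ in the exponent, with $c_m$ unchanged, multiplies $|\Theta|^2$ by $(1-1/m)^{-2m}(1+o(1))\le C$, by the computation in Step 1. Thus $|\partial_t^j\Theta(y(t))|\le C_jm^j$.

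For $|t|,|t'|\le1$, the points $y(t)$ and $y(t')$ are compatible by \eqref{basis}. The main term of \eqref{kernel} is then $\prod\sech(\omega_i(t-t'))$ with $\sum\omega_i^2=1$. Each of its derivatives is bounded independently of $m$, and it equals $1-\frac12(t-t')^2+O((t-t')^4)$.

The error term in \eqref{kernel} is $O(e^{-m})$ on $[-1,1]^2$, and each of its derivatives is bounded by a power of $m$. By interpolation on this square, each of its derivatives is $o(1)$. Differentiating \eqref{kernel} at $t=t'=0$ gives the first three assertions, as well as $|\partial_t^j\Theta(y(t))|\le C_j$. Polarization bounds the symmetrized covariant derivatives of $\Theta$. Since the curvature tensor of $\Y$ is bounded and parallel, the Ricci identities then bound $\nabla^j\Theta$, by induction on $j$.

\smallskip
\noindent\textit{Step 3: separation.}
Let $y,y'\in\Y$ satisfy $|\Theta(y)-\Theta(y')|\le\frac1{10}$. The left-hand sides of \eqref{auto} for $y$ and $y'$ differ by at most $\frac14$. Hence $\|a\|_y\le s/10$ implies $\|a\|_{y'}\le s$.

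Let $b_i$ be a basis as in \eqref{basis} for $y$, and let $b_i'$ be a $|\cdot|_{y'}$-shortest vector of $b_i+\ell L$. For $1\le j\le m^2$ we have $|jb_i|_y\le s/10$, so the class of $jb_i'$ contains a vector $w_j$ with $|w_j|_{y'}\le s$. In particular $|b_i'|_{y'}\le s$. By induction on $j$, the vector $jb_i'-w_j\in\ell L$ has norm at most $3s<\ell$, and therefore vanishes. Taking $j=m^2$ gives $|b_i'|_{y'}\le m^4$.

The number $B(b_i',b_j')-B(b_i,b_j)$ lies in $\ell\mathcal O$. By \eqref{CS}, it and its conjugate are at most $2m^8<\ell$ in absolute value, so it is zero. Hence $b_i\mapsto b_i'$ defines an element $\gamma\in\Gamma$, and $y$ is compatible with $\gamma^{-1}y'$. Since $\prod\cosh t_i\ge1+\frac12\sum t_i^2$, formula \eqref{kernel} yields
\[
|\Theta(y)-\Theta(y')|^2\ge2-\frac{2}{1+\frac12\dist_\Sigma(y,y')^2}-O(e^{-m}).
\]
This proves the last assertion when $\dist_\Sigma(y,y')$ exceeds a small fixed constant. For smaller distances it follows from Step 2 and Taylor's formula.
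\end{proof}

The dimension of $\R^{L/\ell L}$ is far too large for our purposes. We reduce it by a random projection.

\begin{prop}\label{embedding}
There is a smooth embedding $\iota:\Sigma\to\Sph^{n+1}\subset\R^{n+2}$ such that, for unit vectors $e$ and for $j\le4$,
\[
|d\iota(e)|=1+o(1),\qquad|\nabla^j\iota|\le C,\qquad|\iota(y)-\iota(y')|\ge c\min\{1,\dist_\Sigma(y,y')\}.
\]
\end{prop}

\begin{proof}
Let $\mathcal T_0$ be the set of vectors $\nabla^j\Theta_y(e_1,\dots,e_j)$ with $y\in\Sigma$, $0\le j\le4$ and $|e_i|\le1$. It contains $0$. Let $\mathcal T=\mathcal T_0-\mathcal T_0$. By Lemmas \ref{cover} and \ref{theta}, $\mathcal T$ lies in a ball of radius $C$ and has $\epsilon$-nets with at most $(m/\epsilon)^{Cm^2}$ points.

By Dudley's inequality \cite[Theorem 8.1.3]{Ve}, the Gaussian width of $\mathcal T$ satisfies $w(\mathcal T)\le Cm\sqrt{\log m}$. The matrix deviation inequality \cite[Theorem 9.1.1]{Ve}, applied to a normalized Gaussian matrix, provides a linear map $\Pi:\R^{L/\ell L}\to\R^{n+2}$ with
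\[
\sup_{\xi\in\mathcal T}\big||\Pi\xi|-|\xi|\big|\le\frac{C\,w(\mathcal T)}{\sqrt n}=o(1).
\]
Thus $\Pi$ preserves norms, distances and inner products on $\mathcal T_0$ up to $o(1)$.

Set $\iota=\Pi\Theta/|\Pi\Theta|$. The first two estimates follow from Lemma \ref{theta}. So does the third, for distances larger than a small fixed constant. For smaller distances we use Taylor's formula again.
\end{proof}

\subsection{Proof of Theorem \ref{E}}

Let $g_0$ be the round metric, and let $r$ be the $g_0$-distance to $\iota(\Sigma)$. By Proposition \ref{embedding}, the distance from $\iota(y')-\iota(y)$ to $d\iota(T_y\Sigma)$ is at most $C|\iota(y')-\iota(y)|^2$. By Federer's criterion \cite[Theorem 4.18]{Fe}, $\iota(\Sigma)$ has reach at least $c$. So there is $r_0\in(0,\frac12)$, independent of $n$, such that $\{r<3r_0\}$ is a tubular neighborhood. Its points with $r>0$ are written uniquely as
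\[
x=\cos r\,\iota(y)+\sin r\,\omega,
\]
where $y=y(x)\in\Sigma$ and $\omega$ is a unit normal vector to $\iota(\Sigma)$ in the sphere.

Consider the symmetric form on $T_y\Sigma$ given by
\[
\mathcal K_x=-\langle x,\nabla^2\iota\rangle=\cos r\ \iota^*g_0-\sin r\,\langle\omega,\nabla^2\iota\rangle .
\]
After decreasing $r_0$, its eigenvalues with respect to the locally symmetric metric lie in $[\frac12,2]$. Differentiating the equation $\langle x,d\iota_{y(x)}\rangle=0$ gives $dy=\mathcal K_x^{-1}\langle\,\cdot\,,d\iota\rangle$, so the first two derivatives of $x\mapsto y(x)$ are bounded by $C$. Since $d(\cos r)=\langle\,\cdot\,,\iota(y)\rangle$, the first three derivatives of $r$ are bounded by $C$ on $\{r_0/2\le r\le2r_0\}$.

In these coordinates, the round volume element is
\[
J\,(\sin r)^{n-q}\,dr\,d\omega\,dvol_\Sigma,\qquad J=\frac{\det\mathcal K_x}{\sqrt{\det\iota^*g_0}} .
\]
Here $d\omega$ is the standard measure on the normal spheres, while $dvol_\Sigma$ and the determinants refer to the locally symmetric metric. Both matrices have size $q$. Their inverses and their first two covariant derivatives are bounded by $C$. Hence
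\[
|\log J|+|\nabla\log J|+|\nabla^2\log J|\le Cq .
\]

Fix a smooth function $\chi$, supported in $(r_0/2,2r_0)$ and equal to $1$ near $r_0$. We define a smooth metric $g$ on $\Sph^{n+1}$ by
\[
g=e^{2\varphi}g_0+(1-e^{2\varphi})\,dr^2,\qquad\varphi=-\frac{\chi(r)}n\log J .
\]
The tensor $g-g_0$ and its first two $g_0$-covariant derivatives are bounded by $Cq/n=O(n^{-1/5})$. The same is then true of the difference of the two Levi-Civita connections and of its first derivative. Therefore
\[
|sec_g-1|\le Cn^{-1/5},
\]
which is less than $\delta$ for large $n$.

Let $M=\{r=r_0\}$, a closed embedded hypersurface. Near $M$, the $g$-gradient of $r$ is the unit vector field $\partial_r$. The change of metric multiplies the area element of the level sets of $r$ by $e^{n\varphi}=1/J$. That area element becomes
\begin{equation}\label{area}
(\sin r)^{n-q}\,d\omega\,dvol_\Sigma .
\end{equation}
Consequently $M$ has constant mean curvature $H=(n-q)\cot r_0>0$. Its principal curvatures are bounded by $C$, so
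\begin{equation}\label{potential}
Ric_g(\nu)+|A|^2\le Cn .
\end{equation}

The universal cover $\widetilde M$ is the pull-back to $\Y$ of the unit normal bundle of $\iota$. It is complete and diffeomorphic to $\R^q\times\Sph^{n-q}$. Let $\mathcal Z$ be the horizontal lift to $\widetilde M$, through the normal connection, of the vector field $\nabla h$ from \eqref{busemann}. Proposition \ref{embedding} gives $|\mathcal Z|_g\le C$. Normal parallel transport preserves $d\omega$, so \eqref{area} implies
\[
\dv\mathcal Z=\Delta h\ge m^{3/2}.
\]
For $\phi\in C_0^\infty(\widetilde M)$, integration by parts now yields
\[
m^{3/2}\int_{\widetilde M}\phi^2\le-2\int_{\widetilde M}\phi\,\langle\mathcal Z,\nabla\phi\rangle\le C\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}.
\]
Hence $\int|\nabla\phi|^2\ge cm^3\int\phi^2$. Since $m^3/n\to\infty$, comparison with \eqref{potential} shows that $\widetilde M$ is strongly stable for all large $n$. \qed

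\end{document}
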